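\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathbb G}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathfrak L}
\newcommand{\nn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Shat}{\check{\mathcal S}}
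\newcommand{\tf}{\mathrm{tf}}
\newcommand{\wtimes}{\mathbin{\widehat\otimes}}

\title[Scholze's functor and dimension]{On Scholze's functor and the dimension of
Banach space representations of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the size of the representations produced by Scholze's $p$-adic
Jacquet--Langlands functor for $\GL_n(F)$, for all $n$ and $p$. Let $\Pi$ be an
admissible unitary Banach space representation with regular infinitesimal
character. If $F/\Qp$ is tamely ramified, the functor does not lower the
Gelfand--Kirillov dimension of $\Pi$. For arbitrary $F$, it preserves this
dimension when the latter equals the dimension of the flag variety. The proofs
are local.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$, an integer $n\ge2$ and a $p$-adic field $F$. Let $D$ be the
central division algebra over $F$ of invariant $1/n$. Our coefficients lie in a
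large finite extension $L$ of $\Qp$ with ring of integers $\OO$.

Scholze \cite{scholze} uses the Lubin--Tate tower to define functors
$\Sc^i(\pi)=H^i(\PP^{n-1},\FF_\pi)$ from admissible smooth $p$-power torsion
representations of $\GL_n(F)$ to those of $D^\times$. They induce functors
$\Shat^i$ on admissible unitary Banach space representations. The size of such a
representation is measured by its Gelfand--Kirillov dimension $\delta$, called
the $\delta$-dimension in \cite{pas}. Pa\v{s}k\={u}nas proves in
\cite[Thm.\,1.1, 1.2]{pas} that $\Shat^1(\Pi)$ is non-zero and has the same
dimension as $\Pi$, namely $1$, when $n=2$, $F=\Qp$, $p>2$ and $\Pi$ is attached to
a Galois representation with generic reducible reduction. We prove a theorem of
this kind in every rank. Put
$$d_F:=[F:\Qp]\,n(n-1)/2.$$

\begin{thm}\label{A}
Let $\Pi$ be a non-zero admissible unitary $L$-Banach space representation of
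$\GL_n(F)$. Assume that its locally analytic vectors have an infinitesimal
character, which is regular at one embedding $F\hookrightarrow L$ at least.
\begin{itemize}
\item[(a)] If $F/\Qp$ is tamely ramified then $\delta(\Shat^i(\Pi))\ge\delta(\Pi)$
for some $i\le n-1$.
\item[(b)] If $F$ is arbitrary and $\delta(\Pi)\ge d_F$ then
$$\max_i\delta(\Shat^i(\Pi))=\delta(\Pi)=d_F,$$
and the maximum is attained for some $i\le n-1$.
\end{itemize}
\end{thm}

There is no condition on $p$ or on the reduction of $\Pi$, and $\Pi$ need not be
irreducible or of global origin. The number $d_F$ is the dimension of a principal
series representation, and is the expected dimension of the representations in a
$p$-adic Langlands correspondence. The theorems of Pa\v{s}k\={u}nas quoted above
follow: apply (b) to regular lifts of the two mod $p$ principal series in the
block, and use the exactness of $\Sc^1$ on the block, which comes from Ludwig's
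theorem \cite{ludwig}.

For $\GL_2(\Qp)$ the results of \cite{pas} have been extended by Hu--Wang
\cite{hw} and Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{dps}. Dotto--Le Hung
\cite{dlh} treat generic Hecke eigenspaces for inner forms of $\GL_2$. These
papers use global methods. For general $n$ the closest result is due to
Hansen--Mann \cite{hm}. They show that $\dim\Sc^i(\pi)\le\dim\pi+2n-2$ for
admissible mod $p$ representations. If $\pi$ is Cohen--Macaulay, they show that
either all the $\Sc^i(\pi)$ vanish or one of them has dimension at least
$\dim\pi-(2n-2)$. For the representations in Theorem \ref{A} we have neither the
first alternative nor the loss of $2n-2$.

The proof has two halves. We first show that, for a generic maximal nilpotent
subalgebra $\nn$, there are at least $cp^{m\delta(\Pi)}$ independent vectors in
$\Pi$ (after extension of scalars) which are killed by $\nn$ and analytic on a
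congruence subgroup of level about $m$. This is a quantitative form of
Casselman's subrepresentation theorem. We follow the strategy of
Beilinson--Bernstein \cite{bb}, who enlarge the support of a localization one
simple root at a time. Our supports live in characteristic $p$ and need not be
Lagrangian. Instead we bound them by a variety of nilpotent matrix polynomials.
For $n=2$ this variety is cut out by the Casimir ideal of Sorgdrager \cite{sor},
whose choice of filtration we adopt; see also \cite{bhhms}. Its dimension is
estimated by a version of Laumon's isotropy argument for the global nilpotent
cone \cite{laumon}.

In the second half each such vector gives a section of $\FF_\Pi\wtimes\OO$ over a
polydisc of radius about $p^{-m}$, and hence a cohomology class with support in
that polydisc. Here we use the relation between the two period maps that
underlies the work of Pan \cite{pan} and Dospinescu--Rodr\'iguez Camargo
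\cite{drc}. We detect the class by restricting it to a small torus in Drinfeld's
space. This returns the original vector, multiplied by a divisor of the
discriminant of the infinitesimal character. So there are many independent
classes, and the $\Shat^i(\Pi)$ cannot all be small.

\subsection{What is not proved}
One would like to have $\max_i\delta(\Shat^i(\Pi))=\delta(\Pi)$ for every $\Pi$,
and we fall short of this. We do not treat representations which have no
infinitesimal character, or one that is singular at every embedding. If
$\delta(\Pi)<d_F$, we prove only the lower bound, and only for tame $F$. The
opposite inequality is conjectured in \cite{hm}.

\subsection{Outline}
Section \ref{supports} bounds the supports, both for $\GL_n(F)$ and for $D^\times$.
Section \ref{fibres} produces the invariant vectors. Section \ref{geometry}
describes the Lubin--Tate space near a point and contains a computation with
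homogeneous vector bundles. Theorem \ref{A} is proved in section \ref{main}.

\section{Notation}\label{notation}

Let $e$ be the ramification index of $F$, and put $r=n-1$, $s=n^2[F:\Qp]$. We
normalise $\val(p)=1$ and set $\delta(0)=-\infty$. Let $C$ be a complete
algebraically closed extension of $F$ whose residue field has infinite
transcendence degree over $k:=\overline{\mathbb F}_p$. Fix compatible powers
$p^a\in C$, $a\in\mathbb Q$. Fix $\sigma:F\hookrightarrow L$, and embed $L$ in $C$ so
that $\sigma$ becomes the structure map of $C$. We enlarge $L$ when convenient.

Let $\Theta$ be an open bounded invariant lattice in $\Pi$, and let
$M=\Hom_{\Zp}(\Theta,\Zp)$. For $\GL_n(F)$, let $\Theta^i$ be the Tate module of
$\Sc^i(\Pi/\Theta)$, so that $\Shat^i(\Pi)=\Theta^i[1/p]$, as in \cite[\S3.3]{pas}. By
\cite[Thm.\,3.2, 4.4]{scholze}, if $\pi$ is admissible then $H^i(\PP^r_C,\FF_\pi)$ is
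admissible and independent of $C$, and
\begin{equation}\label{primitive}
H^i(\PP^r_C,\FF_\pi)\otimes_{\Zp}\OO_C\longrightarrow
H^i(\PP^r_C,\FF_\pi\otimes_{\Zp}\OO^+)
\end{equation}
is an almost isomorphism.

Throughout, $m$ is a sufficiently large integer, and a \emph{constant} is a
quantity independent of $m$. Let $\OO_m\subset C$ be the ring of integers of a
finite extension of the completed maximal unramified extension of $L$, which
contains the finitely many powers $p^a$ needed at level $m$. Let $\varpi$ be its
uniformizer. For an $\OO_m$-module $Q$ we put $\overline Q=Q/\varpi Q$, and write
$Q_\tf$ for its maximal torsion free quotient.

\begin{lem}\label{length}
Let $\mathcal R$ be a noetherian $\OO_m$-algebra, such that $\overline{\mathcal R}$ is
commutative and finite over a noetherian subring. Let $\len$ denote the length
after localization at a fixed prime of this subring. If $Q$ is a finitely
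generated $\mathcal R$-module with $\len\overline Q<\infty$ then
$\len\overline{Q_\tf}=\len\overline Q-\len Q[\varpi]$.
\end{lem}
\begin{proof}
Let $Q'$ be the torsion submodule. The sequence
$0\to\overline{Q'}\to\overline Q\to\overline{Q_\tf}\to0$ is exact. By d\'evissage $\len$
extends additively to modules killed by a power of $\varpi$. It is finite on $Q'$,
so $\len\overline{Q'}=\len Q'[\varpi]$.
\end{proof}

\section{Supports and nilpotence}\label{supports}

In this section $A$ is either $M_n(F)$ or $D$, and $\Pi$ is a non-zero admissible
unitary representation of $A^\times$ with an infinitesimal character. Put
$d=\delta(\Pi)$.

\subsection{Distribution algebras}
Extend $\val$ to $D$ in the usual way, and to $M_n(F)$ by
$\val(\sum x_{ab}E_{ab})=\min(\val x_{ab}+\frac{b-a}{ne})$. Let $A_0=\{\val\ge0\}$,
and choose an orthogonal $\Zp$-basis $a_1,\dots,a_s$ of $A_0$. Then
$\val a_j=i_j/ne$ with $0\le i_j<ne$. Put
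$$K_m=\exp(p^{m+3}A_0),\quad K=K_0,\quad b_j=[\exp(p^3a_j)]-1\in\Zp[[K]],$$
$$\kappa=\tfrac1{p-1}+\tfrac1{2ne},\quad \omega_j=\kappa+\val a_j,\quad
y_j=p^{-\omega_j/p^m}b_j.$$
Note that $\frac1{p-1}<\omega_j<\frac p{p-1}$. Let $R_m$ be the set of series
$\sum c_\alpha y^\alpha$ in ordered monomials, with $c_\alpha\in\OO_m$ tending to $0$.

Give $b_j$ the weight $\omega_j/p^m$. For $g\in K_3\supset[K,K]$, the binomial
theorem shows that $[g]-1$ has weight at least $p^{-m}(3+\frac1{p-1})$, which
exceeds the weight of every $b_ib_j$. So, as in \cite[\S4]{st}, $R_m$ is a ring,
$\overline R_m=k[y_1,\dots,y_s]$ is commutative, and the distribution algebra
$D(K,L)$ maps to $R_m[1/p]$.

Let $\LL$ be the $\OO_m$-order in $A\otimes_{\Zp}\OO_m$ with basis $p^{-\val a_j}a_j$,
and let $\epsilon=p^{m+3-\kappa}$. The bounds on $\omega_j$ say that the term of degree
$p^m$ is the unique dominant term of $\log(1+b_j)$. Hence the Lie algebra
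$\epsilon\LL$ lies in $R_m$, and its basis vectors reduce to $x_j:=y_j^{p^m}$. We
regard $k[x]=k[x_1,\dots,x_s]$ as the ring of functions on the dual space
$\overline\LL^{\,*}$.

Choose generators $e_1,\dots,e_h$ of $M$ over $\OO[[K]]$. Let $k_L$ be the residue
field of $L$. Filter $k_L[[K]]$ by giving $b_j$ degree $\omega_j$, and give
$M\otimes_\OO k_L$ the filtration generated by the $e_i$ in degree $0$. The
associated graded module, tensored with $k$, is a graded $k[y]$-module $\gr M$ of
Krull dimension $d$.

\begin{lem}\label{Mm}
Let $M_m$ be the $R_m$-submodule of $R_m[1/p]\otimes_{\OO[[K]]}M$ generated by the
$e_i$. Then $\overline M_m\cong\gr M$.
\end{lem}
\begin{proof}
Extend the generators to a filtered free resolution of $M\otimes k_L$ whose
associated graded complex is exact. As $M$ is $\OO$-flat, it lifts to a
resolution $P_2\to P_1\to P_0$ of $M$. In $R_m[1/p]\otimes P_i$, divide each basis
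vector of degree $a$ by $p^{a/p^m}$. Since $m$ is large, these factors are
negligible compared with a uniformizer of $L$. The new bases therefore span a
complex of free $R_m$-modules whose reduction is the graded complex. Its
exactness at $P_1$ shows that the cokernel is torsion free, and hence is $M_m$.
\end{proof}

Let $Z_m\subset\overline\LL^{\,*}$ be the support of $\overline M_m$ over $k[x]$. It has
dimension $d$, and it is stable under the action of the multiplicative group with
weights proportional to the $\omega_j$. In particular, each of its components
contains $0$.

\subsection{Matrix polynomials}
After tensoring with the maximal unramified extension of $\Qp$, the two valued
algebras $D$ and $M_n(F)$ become isomorphic. So the following description applies
to both. Let $\varpi_F$ be a uniformizer of $F$, put $u=\varpi_F\otimes p^{-1/e}$, and
replace $E_{ab}$ by $p^{(a-b)/ne}E_{ab}$. Then $\LL=M_n(\mathfrak F)$ for an order
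$\mathfrak F$ in $F\otimes_{\Zp}\OO_m$, and
$$\overline{\mathfrak F}=\prod_\iota k[u]/(u^e-c_\iota),\qquad c_\iota\in k^\times,$$
where $\iota$ runs over the embeddings of the residue field of $F$ into $k$. The
span of the basis vectors with $i_j=i$ is, in each factor, the span of the
$u^lE_{ab}$ with $nl+b-a=i$.

Reduce $\tr(\phi\xi)$ to a polynomial of degree less than $e$ in $u$, take its
constant term, and sum over $\iota$. This defines a perfect invariant pairing on
$\LL$. It identifies $\overline\LL^{\,*}$ with $\prod_\iota\mathcal V$, where
$\mathcal V\subset M_n(k[u])$ is spanned by the $u^lE_{ab}$ with $0<nl+b-a\le ne$. Up to
scalars, $u^{e-l}E_{ba}$ is dual to $u^lE_{ab}$. Thus $\mathcal V$ consists of the
polynomials of degree at most $e$ whose constant term is strictly upper triangular
and whose coefficient of $u^e$ is lower triangular. Let
$$\NN=\{(\phi_\iota)\in\textstyle\prod_\iota\mathcal V:\ \phi_\iota^n=0
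\text{ in }M_n(k[u])\text{ for all }\iota\}.$$

\begin{prop}\label{nilp}
The radical ideal $I\subset k[x]$ of $\NN$ kills $\overline M_m$.
\end{prop}
\begin{proof}
The dual of $\Pi^{\mathrm{la}}$ is $D(K,L)\otimes_{\OO[[K]]}M$ by \cite[Thm.\,7.1]{st}.
So the centre of the enveloping algebra acts on $M_m[1/p]$ by a character
independent of $m$. Compose the coefficient of degree $j\ge1$ of the characteristic
polynomial $M_n(\mathfrak F)\to\mathfrak F$ with a coordinate function on $\mathfrak F$.
This gives an invariant element $f\in\Sym^j\LL$. If $z$ is its symmetrization then
$\epsilon^jz\in R_m$ reduces to $f(x)$, and it acts on $M_m$ by a scalar divisible by
$\varpi$. Hence, for $\phi\in Z_m$, the matrix $\phi_\iota(u_0)$ is nilpotent whenever
$u_0^e=c_\iota$.

Up to a scalar and diagonal conjugation, the weighted action replaces $\phi(u)$ by
$\phi(tu)$, with $t\in k^\times$ arbitrary. Therefore $Z_m\subset\NN$. Finally, each
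element of $I$ is the $p^m$-th power of an element of $k[y]$ that vanishes on the
support of the fixed module $\gr M$. For large $m$ it kills that module.
\end{proof}

An embedding $\tau:F\to L$ gives a map $\mathfrak F\to\OO_m$, and so a pair
$(\iota,u_\tau)$ with $u_\tau^e=c_\iota$. We write $\phi(\tau)=\phi_\iota(u_\tau)$. The
intersection of $\mathfrak F$ with the $\tau$-factor of $\mathfrak F[1/p]$ is generated
by an element $\eta_\tau$, whose reduction is non-zero and is killed by $u-u_\tau$.
Consequently, for $\xi\in M_n(\OO_m)$,
\begin{equation}\label{symbol}
\epsilon\eta_\tau\xi\in R_m\text{ reduces to the function }
\phi\mapsto\tr(\xi\phi(\tau)),
\end{equation}
up to a fixed element of $k^\times$. If $F$ is tame, the pairs $(\iota,u_\tau)$ are
distinct and $\mathfrak F=\prod_\tau\OO_m$.

\subsection{A dimension estimate}
Let $\mathcal B$ be the flag variety of $\GL_n$ over $k$, of dimension
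$\nu=n(n-1)/2$. A flag is \emph{adapted} to a matrix if the matrix is strictly
triangular with respect to it. The adapted pairs form $T^*\mathcal B$.

\begin{prop}\label{laumon}
Let $u_1,\dots,u_e\in k^\times$ be distinct. The variety of tuples
$(\phi,\beta_1,\dots,\beta_e)\in\mathcal V\times\mathcal B^e$, such that $\phi^n=0$ and
$\beta_i$ is adapted to $\phi(u_i)$, has dimension at most $e\nu$.
\end{prop}
\begin{proof}
Let $a$ be a nilpotent matrix over a field with a derivation $\partial$. Choose $g$
such that $g^{-1}ag$ is strictly upper triangular, and put
$\theta(a)=\tr(a\,\partial g\,g^{-1})$. This expression does not change if $g$ is
multiplied on the right by an upper triangular matrix or by a permutation matrix.
By the Bruhat decomposition it is independent of $g$. It is the value on
$\partial$ of the Liouville form of $T^*\mathcal B$.

Let $X$ be a smooth irreducible locally closed subvariety of the variety in
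question. The form $\phi\,du/(u\prod_i(u-u_i))$ has at most simple poles at
$0,u_1,\dots,u_e,\infty$, and its residues determine $\phi$. The standard flag is
adapted to the residue at $0$, and the opposite flag to the residue at $\infty$. Let
$X'\subset\GL_n$ be the product of the upper and lower unipotent subgroups. It maps
isomorphically onto an open subset of $\mathcal B^2$ by acting on this pair of
flags. Conjugating the residues and the flags by $X'$ therefore gives an immersion
$$X'\times X\hookrightarrow(T^*\mathcal B)^{e+2}.$$

Let $k'$ be the function field of $X'\times X$, and let $\Phi$ be the conjugated form
on $\PP^1_{k'}$. Extend a $k$-derivation $\partial$ of $k'$ by $\partial u=0$. Then
$\theta(\Phi)$ is a rational $1$-form on $\PP^1_{k'}$. At each closed point we may
compute it with a matrix $g$ invertible over the local ring, as $\mathcal B$ is
proper. So $\theta(\Phi)$ is regular away from the $e+2$ points, and its residues
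there are the values of $\theta$ on the residues of $\Phi$. By the residue theorem,
the Liouville form of $(T^*\mathcal B)^{e+2}$ vanishes on $X'\times X$. Hence so does
the symplectic form, and $2\nu+\dim X\le(e+2)\nu$.
\end{proof}

\begin{cor}\label{upper}
We have $\delta(\Pi)\le\dim\NN\le d_F$.
\end{cor}
\begin{proof}
Every nilpotent matrix has an adapted flag, so this follows from Propositions
\ref{nilp} and \ref{laumon}.
\end{proof}

\section{Fibres and invariant vectors}\label{fibres}

Keep the notation of section \ref{supports}, with $A=M_n(F)$. Assume that either
(a) $F$ is tame, or (b) $d=d_F$. Regularity is not needed in this section.

\begin{prop}\label{vectors}
There are a line $\ell\subset C^n$ contained in no $F$-rational hyperplane, and
constants $c,c'>0$, with the following property. For all large $m$ there are an
integer $q\ge cp^{md}$, elements $v_1,\dots,v_q\in\Hom_{\OO_m}(M_m,\OO_C)$ and
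elements $\mu_1,\dots,\mu_q\in M$, such that:
\begin{itemize}
\item[(i)] each $v_i$ is killed by the subalgebra $\Hom(C^n/\ell,\ell)$ of the
$\sigma$-factor of the Lie algebra;
\item[(ii)] $v_i(\mu_j)=0$ for $i\ne j$, and $\val v_i(\mu_i)\le c'$.
\end{itemize}
\end{prop}

Let $\Sigma$ be the set of all embeddings of $F$ in case (a), and $\{\sigma\}$ in case
(b). Let $\mathbf H=\GL_n^\Sigma$ over $\OO_m$, let $\mathbf B$ be its upper triangular
Borel subgroup, and let $\nn$ be the nilradical of the Lie algebra of $\mathbf B$. Put
$$\widetilde\NN=\{(g,\phi)\in\mathbf H_k\times\NN:\
g_\tau^{-1}\phi(\tau)g_\tau\text{ is upper triangular for all }\tau\in\Sigma\}.$$
The pairs $(\iota,u_\tau)$ for $\tau\in\Sigma$ are distinct. Complete them to $e$
distinct points for each $\iota$. Proposition \ref{laumon} gives
\begin{equation}\label{top}
\dim\widetilde\NN\le d_F+\dim\mathbf B.
\end{equation}
We call a component of dimension $d_F+\dim\mathbf B$ a \emph{top component}. There
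are finitely many of them, and they do not depend on $m$.

Let $\mathcal A$ be the $p$-adic completion of $\OO_m[\mathbf H]$. The group $K$ acts
on it by left translation, trivially modulo $p^3$. Hence the completed crossed
product $\mathcal R=\mathcal A\wtimes R_m$ is a noetherian ring with commutative
reduction $k[\mathbf H][y]$. With the diagonal action of $K$,
$\mathcal P=\mathcal A\wtimes M_m$ is a finitely generated $\mathcal R$-module with
reduction $k[\mathbf H]\otimes\overline M_m$. For $\xi$ in the $\tau$-factor of
$\operatorname{Lie}\mathbf H$, define
$$(\xi^\circ f)(g)=\epsilon\eta_\tau\Ad(g_\tau)(\xi)\cdot f(g),\qquad f\in\mathcal P.$$
This operator commutes with $\mathcal A$ and $K$, so it is $\mathcal R$-linear. By
\eqref{symbol} it reduces to multiplication by
$\tr(\xi g_\tau^{-1}\phi(\tau)g_\tau)$, up to a unit. Put
$$\mathcal L=(\mathcal P/\nn^\circ\mathcal P)_\tf.$$
We take supports over $k[\mathbf H][x]$, and write $\len_W$ for the length over this
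ring at the generic point of $W$. The support of $\overline{\mathcal L}$ lies in
$\widetilde\NN$. Fix a $d$-dimensional component $Z$ of $Z_m$.

\begin{lem}\label{start}
The support of $\overline{\mathcal L}$ contains a top component $W$ whose image in
$\NN$ contains $Z$.
\end{lem}
\begin{proof}
The map $\widetilde\NN/\mathbf B\to\NN$ is proper and surjective. In case (b) take any
component $W$ of $\widetilde\NN$ that maps onto $Z$. By \eqref{top} it is a top
component, and it has codimension $\dim\nn$ in $\mathbf H_k\times Z$. At its generic
point $\overline{\mathcal P}$ is Cohen--Macaulay, because $\overline M_m$ has finite
length at the generic point of $Z$. A basis of $\nn$ gives a system of parameters
there, so the Koszul homology $H_1(\nn^\circ,\overline{\mathcal P})$ vanishes at $W$.
This module surjects onto $(\mathcal P/\nn^\circ\mathcal P)[\varpi]$. Lemma
\ref{length} gives $\len_W\overline{\mathcal L}>0$.

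In case (a) let $\mathfrak s=\mathfrak{sl}_n(\OO_m)^\Sigma\subset\LL$, and let
$\widehat U$ be the $p$-adic completion of $U(\epsilon\mathfrak s)$. Two nilpotent
matrices that differ by a scalar are equal, so the map of cones
$\NN\to\overline{\mathfrak s}^{\,*}$ is injective and finite. Thus $M_m$ is finitely
generated over $\widehat U$, and supports may be computed over
$\Sym\overline{\mathfrak s}$.

Represent the infinitesimal character of $M_m$ by a weight $\lambda$ with
$\lambda+\rho$ dominant. Ardakov and Wadsley \cite{aw} construct a sheaf
$\widehat{\mathcal D}$ of completed twisted differential operators on
$\mathbf H/\mathbf B$. It is a quotient of $\OO_{\mathbf H/\mathbf B}\wtimes\widehat U$ in
which $\nn^\circ$ maps to zero. Its reduction is the sheaf of functions on the
cotangent bundle of $(\mathbf H/\mathbf B)_k$. We use two of their results.
\begin{itemize}
\item[(1)] The functor $\Gamma$ is exact on coherent
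$\widehat{\mathcal D}[1/p]$-modules, and $\Gamma(\widehat{\mathcal D})[1/p]$ is the
central reduction of $\widehat U[1/p]$ at $\lambda$; see \cite[\S\S5--6]{aw}.\footnote{In
\cite{aw}, $p$ is assumed very good in order to compute the global sections. This
is unnecessary: before completion they are finitely generated over
$U(\epsilon\mathfrak s)$, and after inverting $p$ they are given by the theorem of
Beilinson--Bernstein. See \cite[\S5.3]{ard}, and also \cite{stanciu}.}
\item[(2)] Let $B$ be the ring of sections of $\widehat{\mathcal D}$ on a translate of
the big cell. If $Q\neq0$ is a finitely generated $p$-torsion free left or right
$B$-module, then $\dim\overline Q\ge\dim\mathbf H/\mathbf B=d_F$; see
\cite[Thm.\,B]{aw}.
\end{itemize}

We claim that in (2) every component of the support of $\overline Q$ has dimension
at least $d_F$. Let $j$ be the codimension of a component, and put
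$E^i=\Ext^i_B(Q,B)$. There are exact sequences
$$0\to\overline{E^i}\to\Ext^i_{\overline B}(\overline Q,\overline B)\to E^{i+1}[\varpi]\to0.$$
At the generic point of the component the middle term is non-zero exactly when
$i=j$. Lemma \ref{length}, applied to $E^{j+1}$ and then to $E^j$, shows that
$E^j_\tf\ne0$. The support of $\overline{E^j}$ has codimension at least $j$, so (2)
gives $2d_F-j\ge d_F$. This proves the claim.

Let $\mathcal Q=(\widehat{\mathcal D}\otimes_{\widehat U}M_m)_\tf$. By (1),
$\Gamma(\mathcal Q)$ is a $p$-adically complete lattice in $M_m[1/p]$, and so it is
commensurable with $M_m$. Its reduction therefore has support $Z_m$, and it embeds
in $\Gamma(\overline{\mathcal Q})$. Hence some component of the support of
$\overline{\mathcal Q}$ has image containing $Z$. By the claim it has dimension at
least $d_F$. The pullback of $\mathcal Q$ to $\mathbf H$ is a quotient of $\mathcal L$,
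so the preimage of this component is the required $W$.
\end{proof}

\begin{lem}\label{horizontal}
There is a constant $c>0$ such that, for all large $m$, some top component $W$
contains $\mathbf H_k\times\{0\}$ and satisfies $\len_W\overline{\mathcal L}\ge cp^{md}$.
\end{lem}
\begin{proof}
Begin with $W$ as in Lemma \ref{start}. Choose a transcendence basis of $k(W)$
containing $d$ of the $x_j$, and let $k'$ be the subfield it generates. Since
$\overline{\mathcal L}$ is a module over $k[\mathbf H][y]$, its length at $W$ is
divisible by the degree of $k(W)(x_1^{1/p^m},\dots,x_s^{1/p^m})$ over $k(W)$. Thus
$\len_W\overline{\mathcal L}\ge p^{md}/[k(W):k']$. As $0\in Z$, the component $W$ contains
$g\mathbf B\times\{0\}$ for some $g\in\mathbf H(k)$.

Let $\mathbf P$ be the minimal parabolic subgroup attached to a simple root. Suppose
that a top component $W$ of the support of $\overline{\mathcal L}$ contains
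$X\times\{0\}$, with $X$ irreducible. We claim that there is a top component
$W'\supset X\mathbf P\times\{0\}$ with
$\len_{W'}\overline{\mathcal L}\ge c''\len_W\overline{\mathcal L}$, for a constant $c''>0$.
The lemma follows by applying the claim along a reduced expression for the longest
element of the Weyl group.

If $W$ is $\mathbf P$-stable, take $W'=W$. Otherwise $W^+=W\mathbf P$ is closed and
irreducible, of dimension $\dim W+1$. Let $\mathfrak u$ be the nilradical of
$\operatorname{Lie}\mathbf P$, let $\xi$ be the simple root vector, and let $f$ be the
reduction of $\xi^\circ$. Put $\mathcal K=(\mathcal P/\mathfrak u^\circ\mathcal P)_\tf$. Then
$\xi^\circ$ acts on $\mathcal K$, and $\mathcal L=(\mathcal K/\xi^\circ\mathcal K)_\tf$.

Every nilpotent element of $\operatorname{Lie}\mathbf P_k$ is $\mathbf P$-conjugate into
$\nn$. So the support of $\overline{\mathcal K}$ lies in $\widetilde\NN\mathbf P$, which has
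dimension at most $\dim W+1$, and it meets $\{f=0\}$ inside $\widetilde\NN$. Right
translation by $\mathbf P(\OO_m)$ acts on $\mathcal K$. As $\mathbf P$ is connected, the
associated primes of $\overline{\mathcal K}$ are $\mathbf P$-stable. The only one whose
variety contains $W$ is therefore that of $W^+$, and $f$ is not a zero divisor on
$\overline{\mathcal K}$ at $W$. By \cite[Lem.\,A.2.7]{fulton},
$$\len_W\overline{\mathcal L}\le\len_W(\overline{\mathcal K}/f)
=\ord_W(f|_{W^+})\len_{W^+}\overline{\mathcal K}.$$
Let $W'$ be a component of $W^+\cap\{f=0\}$ containing $X\mathbf P\times\{0\}$. It is a
top component. The module $(\mathcal K/\xi^\circ\mathcal K)[\varpi]$ is a quotient of
$\overline{\mathcal K}[f]$. So Lemma \ref{length} and the same formula give
$$\len_{W'}\overline{\mathcal L}\ge
\len_{W'}(\overline{\mathcal K}/f)-\len_{W'}(\overline{\mathcal K}[f])
\ge\len_{W^+}\overline{\mathcal K}.$$
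The finitely many integers $\ord_W(f|_{W^+})$ do not depend on $m$, and the claim
follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vectors}]
By Proposition \ref{nilp}, $k(\mathbf H)\otimes_{k[\mathbf H]}\overline{\mathcal L}$ is a
module over the quotient of $k(\mathbf H)[x]$ by $I$ and the reduction of $\nn^\circ$.
This ring is independent of $m$, and has finite length at the component $W$ of
Lemma \ref{horizontal}. The module is generated by the elements $y^\alpha e_i\in M_m$
with all $\alpha_j<p^m$. Hence, after decreasing $c$, some $q\ge cp^{md}$ of these
elements are linearly independent over $k(\mathbf H)$.

The $p$-adic completion of $\mathcal A_{(\varpi)}\otimes_{\mathcal A}\mathcal L$ is
topologically free over the completion of the discrete valuation ring
$\mathcal A_{(\varpi)}$, and our $q$ elements are part of a basis. Take the
corresponding coordinate functions, and evaluate them at a fixed
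$g\in\mathbf H(\OO_C)$ whose reduction is generic over $k$. We obtain
$v_1,\dots,v_q:M_m\to\OO_C$ killed by $\Ad(g)\nn$. Let $\mu_1,\dots,\mu_q$ be the
corresponding elements $b^\alpha e_i$ of $M$. Then (ii) holds with $c'=\sum_j\omega_j$.
Assertion (i) holds for the line $\ell$ given by the first column of $g_\sigma$. Its
coordinates are algebraically independent over $\overline{\mathbb Q}_p$, so it lies in
no $F$-rational hyperplane.
\end{proof}

\section{Geometric part}\label{geometry}

\subsection{The Lubin--Tate space near a point}
We work with $v$-sheaves over $C$, and use the following description from
\cite[\S\S6--7]{sw} and \cite[Lectures 23--24]{berkeley}. Let $\mathcal E=\OO(1/n)$ on
the Fargues--Fontaine curve of $F$, and let $\mathbb B$ be its sheaf of global
sections, a perfectoid open unit disc. The Lubin--Tate space $\MM\subset\mathbb B^n$ of
infinite level classifies injections $w:\OO^n\to\mathcal E$ whose cokernel is a line
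bundle on the divisor $\infty_\sigma$ given by the untilt. For each $\tau:F\to C$, let
$a_\tau(w)$ be the fibre of $w$ at the corresponding divisor $\infty_\tau$. The period
maps
$$w\mapsto\operatorname{im}a_\sigma(w)\in\PP^r,\qquad w\mapsto\ker a_\sigma(w)\in\Omega$$
are torsors under $\GL_n(F)$ and $D^\times$ respectively. Here $\Omega$ is Drinfeld's
space of lines contained in no $F$-rational hyperplane. The sheaf $\FF_\pi$ is
obtained from the first torsor.

Choose $z\in\MM(C)$ above the line $\ell$ of Proposition \ref{vectors}. For $w\in\MM$
we have $\det w=t(w)\det z$ with $t(w)\in F^\times$. Choose bases in which
$a_\sigma(z)=\mathrm{diag}(0,1,\dots,1)$ and $a_\tau(z)=1$ for $\tau\ne\sigma$. These bases
embed both $\GL_n(F)$ and $D^\times$ in $\mathbf G=\prod_\tau\GL_{n,C}$. Let $\mathbf N^+$ and
$\mathbf N^-$ be the unipotent subgroups of the $\sigma$-factor given by the first row
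and the first column. Let $\mathbf P^\pm=\mathbf M\mathbf N^\pm$ be the corresponding
parabolic subgroups of $\mathbf G$. We write $\mm$ and $\nn^\pm$ for the Lie algebras of
$\mathbf M$ and $\mathbf N^\pm$, so that $\nn^+=\Hom(C^n/\ell,\ell)$.

Let $\mathbf Y$ be the variety of tuples $((a_\tau)_\tau,t)$ in which $a_\sigma$ has rank
$r$ and the other entries are invertible. We have a map $\mathbf y:\MM\to\mathbf Y$. It is
equivariant for the transitive action of $\mathbf G\times\mathbf G$ given by
$$(g,g')(a_\tau,t)=(g'_\tau a_\tau g_\tau^{-1},\ t\det g'_\sigma/\det g_\sigma).$$
The stabilizer of $\mathbf y_0=\mathbf y(z)$ is $(\mathbf N^+\times\mathbf N^-)\rtimes\mathbf M$,
with $\mathbf M$ embedded diagonally. A point near $\mathbf y_0$ can thus be written as
\begin{equation}\label{charts}
(g,n^+(T))\,\mathbf y_0=(n^-(S),g')\,\mathbf y_0,
\end{equation}
where $n^\pm:\mathbb A^r\to\mathbf N^\pm$ are the obvious isomorphisms. Here $T$, $S$,
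$g\mathbf N^+$ and $g'\mathbf N^-$ are analytic functions of the point. Moreover $T$ and $S$
are affine coordinates on $\PP^r=\mathbf G/\mathbf P^-$ and on
$\Omega\subset\mathbf G/\mathbf P^+$.

Let $\GG_j\subset\mathbf G$ be the affinoid subgroup of elements congruent to $1$ modulo
$p^j$. Let $\Lambda\subset\mathbb B$ be a closed disc about $0$. It is a quasi-compact open
$\OO_D$-submodule, it is $p$-adically complete, and $\mathbb B=\Lambda[1/p]$. Put
$U_j=\MM\cap(z+p^j\Lambda^n)$.

\begin{lem}\label{local}
There is an integer $c$ such that the following hold for all large $j$.
\begin{itemize}
\item[(i)] $\mathbf y(U_j)\subset(\GG_{j-c}\times\GG_{j-c})\mathbf y_0$.
\item[(ii)] $U_j$ is stable under $1+p^{j+c}\OO_D$. An element of $\GL_n(F)$ or of
$D^\times$ which carries a point of $U_j$ into $U_j$ lies in $\GG_{j-c}$.
\item[(iii)] The images of $U_j$ under the period maps, as $v$-sheaves, contain the
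polydiscs $|T|\le|p^{j+c}|$ and $|S|\le|p^{j+c}|$.
\end{itemize}
\end{lem}
\begin{proof}
The maps $a_\tau$ are linear on $\mathbb B^n$, and $\det$ is multilinear. They are
bounded on $\Lambda^n$ by quasi-compactness. This gives (i).

The first assertion of (ii) is clear. By compactness there is $c$ such that
$z(\xi)\notin p^c\Lambda$ for all primitive $\xi\in\OO_F^n$, and $\xi z\notin p^c\Lambda^n$ for
all $\xi\in\OO_D^\times$. For $j\ge c$ the same then holds with any $w\in U_j$ in place of
$z$. So if $w(\gamma-1)$ or $(\gamma-1)w$ lies in $p^j\Lambda^n$, then $\gamma-1$ is divisible
by $p^{j-c}$. This gives (ii), after increasing $c$.

The condition that $a_\sigma(w)$ takes values in the hyperplane with coordinate $T$
has the form $\Psi_0(w)+\sum T_i\Psi_i(w)=0$, for linear maps
$\Psi_i:\mathbb B^n\to\mathbb A^n$. The same holds for the condition that $a_\sigma(w)$
kills the line with coordinate $S$. In the two cases $\Psi_0$ comes from a
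modification of $\mathcal Hom(\OO^n,\mathcal E)$ of slope $0$, and so it is a torsor under
$M_n(F)$, respectively $D$. Hence $\Psi_0(\Lambda^n)$ contains a polydisc about $0$, while
all the $\Psi_i(\Lambda^n)$ are bounded. Successive approximation, starting from $z$, now
gives $v$-locally a solution $w\in z+p^j\Lambda^n$.

In the first case $w$ maps $\OO^n$ to a modification of $\mathcal E$ which is trivial at
each geometric point. It is an isomorphism, since its columns are $F$-linearly
independent by the proof of (ii). In the second case $w$ extends to a non-zero map to
$\mathcal E$ from a modification of $\OO^n$ isomorphic to $\mathcal E$, and this again is an
isomorphism. So $w\in U_j$.
\end{proof}

\subsection{Homogeneous vector bundles}
Let $E$ be a $U(\mm)$-module. Then $E[T]$ is the space of polynomial sections of the
homogeneous bundle with fibre $E$ over the chart $\mathbf N^+\subset\mathbf G/\mathbf P^-$.
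The Lie algebra of $\mathbf G$ acts on it, and on the \v{C}ech complex
$$\mathcal C(E):\quad E[T]\to\bigoplus_iE[T,T_i^{-1}]\to\dots\to E[T_1^{\pm1},\dots,T_r^{\pm1}],$$
placed in degrees $0,\dots,r$. The standard basis vector $\xi_i$ of $\nn^-$ acts as the
sum of a quadratic vector field and $\sum_jq_{ij}T_j$. Up to sign, $q_{ij}\in\mm$ is the
bracket of $\xi_i$ with the $j$-th basis vector of $\nn^+$.

The only cohomology of $\mathcal C(E)$ is $(T_1\cdots T_r)^{-1}E[T^{-1}]$, in degree $r$. As
$\nn^-$ raises the degree in $T$, it kills the class of $v/T_1\cdots T_r$ for $v\in E$. We
obtain a composite
\begin{equation}\label{Delta}
E\to\mathbb H^r(\nn^-,\mathcal C(E))\to H^r(\nn^-,E[T])\xrightarrow{T=0}H^r(\nn^-,E)=E.
\end{equation}
It is natural in $E$, so it is given by an element $\Delta$ of the enveloping algebra of
$\mm_\sigma=\mathfrak{gl}_1\times\mathfrak{gl}_r$.

The centre $Z(\mathfrak{gl}_n)$ acts on $\nn^+$-invariants and on $\nn^-$-coinvariants
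through the same Harish-Chandra map to $Z(\mm_\sigma)$. We identify this map with the
inclusion $C[\lambda_1,\dots,\lambda_n]^{S_n}\subset C[\lambda_1,\dots,\lambda_n]^{S_1\times S_r}$.

\begin{lem}\label{capelli}
The element $\Delta$ is a non-zero scalar multiple of $\prod_{j>1}(\lambda_1-\lambda_j)$.
\end{lem}
\begin{proof}
The maps in \eqref{Delta} are $\mm$-equivariant when both ends are twisted by
$\det\nn^+$. So $\Delta$ is central. Take $E=U(\mm_\sigma)$. To extend
$1/T_1\cdots T_r$ to a cocycle of the double complex, one alternately applies the Lie
algebra differential and a $U(\mm_\sigma)$-linear splitting of the \v{C}ech differential,
$r$ times. Hence $\Delta$ has degree at most $r$.

Its symbol in degree $r$ results from the same construction with the commuting
operators $\sum_jq_{ij}T_j$. For the operators $T_i$ the result is $\pm1$, as one sees in
one variable. So the symbol is $\pm\det(q_{ij})$. This is non-zero, because the
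$q_{ij}$ are linearly independent.

Now let $E$ be irreducible and algebraic. Then $\mathcal C(E)$ computes cohomology with
support at $T=0$. Thus $\mathcal C(E)\to E$ factors, in the derived category of
$\nn^-$-modules, through the cohomology of the bundle on $\PP^r$. By Bott's theorem
this cohomology vanishes if $\lambda_1=\lambda_j$ for some $j>1$. Such weights are Zariski
dense in each of these $r$ hyperplanes, and the lemma follows.
\end{proof}

\section{Main result}\label{main}

Let $\Pi$ be as in Theorem \ref{A}, and choose $\sigma$ so that the infinitesimal character
is regular at $\sigma$. Put
$$d'=\max_{i\le r}\delta(\Shat^i(\Pi)),\qquad N=m^2.$$
We consider pairs $(J,Q)$, depending on $m$, of the following kind. The group
$J\subset D^\times$ is the subgroup $K_j$ of section \ref{supports}, with $j-m$ constant.
The module $Q$ is a direct sum of at most $N^s$ modules $\OO_C/p^l$ with integers
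$l\le N$. It carries a smooth $\OO_C$-linear action of $J$ which is trivial on $Q/pQ$. Put
$$\mathcal G=\FF_{\Theta/p^N}\otimes_{\Zp}\OO^+\otimes_{\OO_C}Q,\qquad
\mathcal H=H^r([\PP^r_C/J],\mathcal G).$$

\begin{prop}\label{small}
There is a constant $a$ such that every finitely generated submodule of $p^a\mathcal H$
can be generated by $O(N^{s+1}p^{md'})$ elements. If $d'=-\infty$, this means that
$p^a\mathcal H=0$.
\end{prop}
\begin{proof}
Say that an $\OO_C$-module $X$ has type $(a,q)$ if the finitely generated submodules of
$p^aX$ can be generated by $q$ elements. As $\OO_C$ is a valuation ring, types pass to
subquotients and add in extensions.

By admissibility, $\Sc^i(\Pi/\Theta)$ modulo its divisible part is killed by a fixed
power of $p$. So the long exact sequences for multiplication by $p^l$ on $\Pi/\Theta$,
together with \eqref{primitive}, show that the natural $J$-equivariant maps
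$$\Theta^i\otimes_{\Zp}Q\longleftarrow\bigl(\varprojlim_l\Sc^i(\Theta/p^l)\bigr)\otimes_{\Zp}Q
\longrightarrow H^i(\PP^r_C,\mathcal G)$$
have kernels and cokernels killed by a constant power of $p$. The $p$-adic filtration of
$\Theta^i\otimes Q$ has at most $N$ graded pieces. Each is a sum of at most $N^s$ copies of
$\Theta^i/p\otimes\OO_C/p$. By the Hochschild--Serre spectral sequence, it remains to show
that $\dim_{\mathbb F_p}H^*(K_j,\Theta^i/p)=O(p^{jd'})$ for $i\le r$.

Filter $\mathbb F_p[[K]]$ by the powers of its maximal ideal, so that the graded ring is
$\mathbb F_p[b_1,\dots,b_s]$. The dimension in question is at most that of the Koszul
homology of $b_1^{p^j},\dots,b_s^{p^j}$ on $\gr(\Theta^i/p)^\vee$. This module has dimension
at most $d'$. After extending scalars to $k$ and changing variables linearly, it is
finite over $k[b_1,\dots,b_{d'}]$. The Koszul homology of the $p^j$-th powers of these $d'$
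variables has dimension $O(p^{jd'})$. Each further variable at most doubles it.
\end{proof}

Let $E$ be the $\OO_C$-module of $\nn^+$-invariants in $\Hom_{\OO_m}(M_m,\OO_C)$.

\begin{prop}\label{large}
There are a pair $(J,Q)$ and an $\OO_C$-linear map $\alpha:E\to\mathcal H$ such that
$\alpha(v)=0$ implies $\val v(\mu)\ge N-O(m)$ for all $\mu\in M$.
\end{prop}
\begin{proof}
We use integers $m<j_1<\dots<j_7$. Each exceeds the previous one by a constant, chosen
large enough for the assertions below. As $\epsilon\LL\subset R_m$, the exponential series
defines an analytic action of $\GG_{m+c}$ on $\Hom(M_m,\OO_C)$, for a constant $c$. It
agrees with the action of $\GL_n(F)\cap\GG_{m+c}$. Restriction to $M$ gives an
equivariant map
\begin{equation}\label{toTheta}
\Hom_{\OO_m}(M_m,\OO_C)\to\Hom_{\Zp}^{\mathrm{cont}}(M,\OO_C)=\Theta\wtimes_{\Zp}\OO_C.
\end{equation}

\emph{Step 1: local sections.}
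Let $\DD\subset\PP^r$ be the polydisc $|T|\le|p^{j_2}|$. For $I\subset\{1,\dots,r\}$, let
$\DD_I\subset\DD$ be defined by $|T_i|=|p^{j_2}|$ for $i\in I$, and put
$B_I=E\wtimes\OO^+(\DD_I)$. We view $f\in B_I$ as a function on a subset of $\mathbf G$ by
setting $f(n^+(T)h)=h^{-1}f(T)$. Here $h\in\mathbf P^-\cap\GG_{m+c}$ acts on $E$ through
$\mathbf M$. Then $\GG_{j_3}$ acts analytically on $B_I$ by left translation. The
description of the stabilizer of $\mathbf y_0$ shows that
\begin{equation}\label{tilde}
\tilde f\bigl((g,g')\mathbf y_0\bigr)=g\,f(g')\qquad(g,g'\in\GG_{m+c})
\end{equation}
is well defined wherever $f(g')$ is.

Let $U\subset U_{j_1}$ be the preimage of $\DD$. By Lemma \ref{local}, $U\to\DD$ is a cover,
and $\tilde f\circ\mathbf y$ is defined above $\DD_I$. Two points of a fibre differ by an
element of $\GL_n(F)\cap\GG_{m+c}$, for which $\tilde f$ is equivariant. So, through
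\eqref{toTheta}, $\tilde f\circ\mathbf y$ descends to a section of
$\FF_{\Theta/p^N}\otimes\OO^+$ over $\DD_I$. This construction commutes with the action of
$J:=K_{j_5}\subset D^\times$.

\emph{Step 2: global classes.}
By Lemma \ref{capelli}, $\Delta$ divides the discriminant $\prod_{i\ne j}(\lambda_i-\lambda_j)$
in $Z(\mm_\sigma)$. By regularity the discriminant acts on $E$ by a non-zero constant. So a
fixed element of $Z(\mm_\sigma)$ inverts $\Delta$ on $E[1/p]$. Combine it with the universal
cocycle in the proof of Lemma \ref{capelli}. For $v\in E$ we obtain a cocycle $\omega_v$ of
total degree $r$ in $\Hom(\bigwedge^\bullet\nn^-,\mathcal C(E[1/p]))$, linear in $v$. Its
component with $I=\emptyset$ sends $\xi_1\wedge\dots\wedge\xi_r$ to a polynomial with
constant term $v$. The construction involves only a fixed finite set of Laurent
monomials and of elements of $U(\mm)$. Hence, for a constant integer $b$, the coefficients of
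$p^{bm}\omega_v$ lie in the $B_I$.

We turn this into a group cocycle by van Est integration. Let $\mathbb X_j$ be the image
of $\GG_j$ in $\mathbf G/\mathbf N^-$. It is a polydisc, with a section
$\varsigma:\mathbb X_j\cong\mathbf P^+\cap\GG_j$. An element
$\omega\in\Hom(\bigwedge^l\nn^-,B_I[1/p])$ defines the $l$-form $g'\mapsto g'\omega$ along the
fibres of $\GG_{j_4}\to\mathbb X_{j_4}$. Under this correspondence the Lie algebra
differential becomes the de Rham differential. The fibres are polydiscs in affine spaces
under $\mathbf N^-$, and left translations are affine maps between them.

For $\gamma_0,\dots,\gamma_l\in J$ and $x\in\mathbb X_{j_4}$, integrate this form term by term
over the affine simplex with vertices $\gamma_i\varsigma(\gamma_i^{-1}x)$. The factorials in
the denominators are absorbed, since $\GG_{j_3}$ acts analytically and $j_4-j_3$ is large.
The result is a homogeneous continuous $J$-cochain with values in
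$B_I\wtimes\OO(\mathbb X_{j_4})$, and it is integral if $\omega$ is. By Stokes' formula this is
a map of complexes.

Let $Q$ be the image of $\OO^+(\mathbb X_{j_4})$ in $\OO^+(\mathbb X_{j_4+1})/p^N$. It is the
sum of one copy of $\OO_C/p^{N-l}$ for each monomial of degree $l<N$, and $J$ acts
trivially on $Q/pQ$. By Step 1, $p^{bm}\omega_v$ now gives an $r$-cocycle in the total
complex of the continuous $J$-cochains of the $H^0(\DD_I,\mathcal G)$.

Let $\PP^\circ\subset\PP^r$ be the open subspace $\max|T_i|\ge|p^{j_2}|$, including the
hyperplane at infinity. Then $\DD$ and $\PP^\circ$ form a $J$-stable open cover of $\PP^r$,
with intersection $\bigcup_i\DD_{\{i\}}$. So the total complex of the
$R\Gamma([\DD_I/J],\mathcal G)$ is the fibre of the restriction map from $[\PP^r/J]$ to
$[\PP^\circ/J]$. Our cocycle therefore defines a class $\alpha(v)\in\mathcal H$. Its
restriction to $[\DD/J]$ is represented by the component with $I=\emptyset$.

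\emph{Step 3: restriction to Drinfeld's space.}
Let $\mathbb T\subset\Omega$ be the torus $|S_1|=\dots=|S_r|=|p^{j_7}|$. Let $U'$ be the
$J$-orbit of its preimage in $U_{j_6}$. By Lemma \ref{local}, $U'\to\mathbb T$ is a
$J$-torsor, and $U'\subset U$. Hence there is a map $\mathbb T=[U'/J]\to[\DD/J]$, under which
$\FF_{\Theta/p^N}$ pulls back to the constant sheaf $\Theta/p^N$.

For $w\in U'$, write $\mathbf y(w)=(n^-(S),g')\mathbf y_0$ as in \eqref{charts}. Then
$x(w)=g'\mathbf N^-$ defines a $J$-equivariant map $U'\to\mathbb X_{j_4+1}$. Pair $\Theta$ with
$\mu\in M$, and evaluate $Q$ at $x(w)$. This gives an $\OO_C$-linear map
$$\beta_\mu:\mathcal H\to H^r(\mathbb T,\OO^+/p^N).$$
If $f\in B_\emptyset$ and $g'$ lies in the fibre above $x(w)$, then \eqref{tilde} gives
$\widetilde{g'f}(\mathbf y(w))=n^-(S)f(1)$. So the integrand of Step 2 is constant on the
simplex, and
$$\beta_\mu(\alpha(v))=p^{bm}\varphi\cdot[\mathrm{vol}],\qquad
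\varphi(S)=(n^-(S)v)(\mu).$$
Here $\mathrm{vol}$ is the $\OO^+(U')$-valued cocycle given by the volume of the simplex.
The function $\varphi$ is analytic on the polydisc bounded by $\mathbb T$, so its norm on
$\mathbb T$ is at least $|\varphi(0)|=|v(\mu)|$.

The cocycle $\mathrm{vol}$ is the antisymmetrization of a cup product. In
$H^r(\mathbb T,\OO)$ its class is the product of the $r$ coordinates of the class of the
$\mathbf N^-$-torsor of all $g'$ above $x(w)$. To identify this torsor, let
$\mathbf e_0,\dots,\mathbf e_r$ be the basis of $C^n$. Such a $g'$ amounts to a vector
$g'_\sigma\mathbf e_0$ with
$$\det(g'_\sigma\mathbf e_0,a_\sigma\mathbf e_1,\dots,a_\sigma\mathbf e_r)=t(w).$$
Use $\zeta=\det z$ as a local parameter at $\infty_\sigma$. If
$\tilde S_i\in\mathbb B_{\mathrm{dR}}^+/\zeta^2$ lifts $S_i$, then
$\zeta^{-1}w(\mathbf e_0+\sum\tilde S_i\mathbf e_i)$ is such a vector. Adding $\zeta c_i$ to
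$\tilde S_i$ changes it by $\sum c_ia_\sigma\mathbf e_i$. So our torsor is the torsor of lifts
of $S_1,\dots,S_r$.

Pass to the perfectoid $\Zp^r$-cover of $\mathbb T$ obtained by extracting $p$-power roots of
the $S_i/p^{j_7}$. There Teichm\"uller representatives provide lifts. The $i$-th coordinate
of the class is therefore $c_0S_i\chi_i$, where $\chi_i$ is the $i$-th coordinate character
of $\Zp^r$ and $c_0\in C^\times$ is a constant. Moreover, $H^r(\mathbb T,\OO^+)$ is almost
isomorphic to the group cohomology of this cover, as in \cite[\S5]{rigid}. Projection onto
the monomials with integral exponents gives an $\OO(\mathbb T)$-linear map
$H^r(\mathbb T,\OO)\to\OO(\mathbb T)$. It sends $\chi_1\cup\dots\cup\chi_r$ to $1$, and integral
classes into $\OO^+(\mathbb T)$.

If $\alpha(v)=0$ then $p^{bm}\varphi[\mathrm{vol}]$ is divisible by $p^N$ in
$H^r(\mathbb T,\OO^+)$. Hence $p^{bm}c_0^rS_1\cdots S_r\varphi$ is divisible by $p^N$ in
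$\OO^+(\mathbb T)$, and
$$\val v(\mu)\ge N-bm-r(j_7+\val c_0).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In case (b) we have $d=\delta(\Pi)=d_F$ by Corollary \ref{upper}. So in both cases Proposition
\ref{vectors} provides $v_1,\dots,v_q\in E$ with $q\ge cp^{md}$.

Suppose that $d'<d$. By Proposition \ref{small}, for large $m$ the module spanned by the
$p^a\alpha(v_i)$ can be generated by fewer than $q$ elements. By Nakayama's lemma one of the
$p^a\alpha(v_i)$ is a linear combination of the others. Thus $\alpha(p^av)=0$ for some
$v=v_i+\sum_{j\ne i}c_jv_j$ with $c_j\in\OO_C$. Proposition \ref{large} gives
$$m^2-O(m)\le a+\val v(\mu_i)\le a+c',$$
which is false for large $m$. Hence $d'\ge d$. This proves (a) and the lower bound in (b).

Dospinescu and Rodr\'iguez Camargo \cite{drc} prove that if $\Pi^{\mathrm{la}}$ has an
infinitesimal character then every $\Shat^i(\Pi)^{\mathrm{la}}$ has the same infinitesimal
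character. Corollary \ref{upper} with $A=D$ therefore gives $\delta(\Shat^i(\Pi))\le d_F$ for
all $i$. This completes the proof of (b).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ard} K. Ardakov, \emph{Equivariant $\mathcal D$-modules on rigid analytic spaces},
arXiv:1708.07475.
\bibitem{aw} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic
analytic groups}, Ann. of Math. 178 (2013).
\bibitem{bb} A. Beilinson, J. Bernstein, \emph{A generalization of Casselman's submodule
theorem}, Progr. Math. 40, Birkh\"auser, 1983.
\bibitem{bhhms} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, \emph{Gelfand--Kirillov
dimension and mod $p$ cohomology for $\GL_2$}, arXiv:2009.03127.
\bibitem{dps} G. Dospinescu, V. Pa\v{s}k\={u}nas, B. Schraen, \emph{Gelfand--Kirillov dimension
and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2201.12922.
\bibitem{drc} G. Dospinescu, J. E. Rodr\'iguez Camargo, \emph{A Jacquet--Langlands functor for
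$p$-adic locally analytic representations}, arXiv:2411.17082.
\bibitem{dlh} A. Dotto, B. V. Le Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology
for inner forms of $\GL_2$}, arXiv:2604.15164.
\bibitem{fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{hm} D. Hansen, L. Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic
Jacquet--Langlands correspondence}, arXiv:2207.04073.
\bibitem{hw} Y. Hu, H. Wang, \emph{On some mod $p$ representations of quaternion algebra over
$\Qp$}, arXiv:2201.01464.
\bibitem{laumon} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57
(1988).
\bibitem{ludwig} J. Ludwig, \emph{A quotient of the Lubin--Tate tower}, Forum Math. Sigma 5
(2017).
\bibitem{pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular
curves II}, arXiv:2209.06366.
\bibitem{pas} V. Pa\v{s}k\={u}nas, \emph{On some consequences of a theorem of J. Ludwig},
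J. Inst. Math. Jussieu 21 (2022).
\bibitem{st} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and
admissible representations}, Invent. Math. 153 (2003).
\bibitem{rigid} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum
Math. Pi 1 (2013).
\bibitem{scholze} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann.
Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{sw} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1
(2013).
\bibitem{berkeley} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry},
Ann. of Math. Stud. 207, 2020.
\bibitem{sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations
with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
\bibitem{stanciu} I. Stanciu, \emph{Primitive ideals in the affinoid enveloping algebras of
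semisimple Lie algebras}, arXiv:2103.16906.
\end{thebibliography}
\end{document}
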